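\documentclass[reqno]{amsart}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\ini}{in}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{question}{Question}[section]

\begin{document}

\title{Being free-by-cyclic is a profinite property}
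\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated residually finite group with the same finite quotients as a free-by-cyclic group $F_d\rtimes\Z$ is itself free-by-cyclic. Hence every theorem on profinite rigidity within this class holds among all finitely generated residually finite groups.
\end{abstract}

\maketitle

\noindent How much do the finite quotients of a free-by-cyclic group know about it? Work on this question has mostly compared free-by-cyclic groups with one another. Several large families are distinguished from all other members of the class by their finite quotients \cite{BRW,BP,HKu,AHLP}. In contrast, Nyberg-Brodda \cite{NB} recently found non-isomorphic free-by-cyclic groups with isomorphic profinite completions, answering a question of Bridson \& Reid \cite{BR}.

None of these results says which groups \emph{outside} the class can have the same finite quotients as a group inside it. In this article we show that there are none.

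Let $H$ be a group and let $\psi\colon H\to\Z$ be an epimorphism with kernel $N$. We call $\psi$ \emph{homologically free of rank $n$} if
\begin{equation}\label{Eq:Schreier}
H_1(N\cap U;\Z)\cong\Z^{\,1+(n-1)[N:N\cap U]}\qquad\text{for every finite index subgroup }U\le H.
\end{equation}
If $N\cong F_n$, then this is Schreier's formula.

\begin{theorem*}
Let $H$ be a finitely generated residually finite group.
\begin{enumerate}[label=\normalfont(\Roman*)]
\item If $\widehat H\cong\widehat G$ for some $G=F_d\rtimes\Z$, then $H$ has a homologically free epimorphism to $\Z$.
\item The kernel of a homologically free epimorphism $H\to\Z$ of rank $n$ is isomorphic to $F_n$.
\end{enumerate}
In particular, if $H$ has the same finite quotients as a free-by-cyclic group, then $H$ is free-by-cyclic.
\end{theorem*}

We assume nothing about the presentations, dimension or subgroups of $H$, and nothing about the monodromy or Betti number of $G$. Combining the Theorem with the relative results of \cite{BP}, \cite{BRW,HKu}, \cite{AHLP} and \cite{HKu}, respectively, gives the following.

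\begin{corollary*}
The following groups are profinitely rigid among all finitely generated residually finite groups: the free-by-cyclic groups with non-trivial center; the groups $F_2\rtimes\Z$ with first Betti number $1$; and the hyperbolic free-by-cyclic group of \cite{AHLP}. A generic free-by-cyclic group, in the sense of \cite{HKu}, has finite genus.
\end{corollary*}

The Theorem also contains the profinite rigidity of free groups, which is Remeslennikov's problem \cite[Question~12]{NRR}. Indeed, if $L$ is finitely generated and residually finite with $\widehat L\cong\widehat{F_n}$, then the projection $L\times\Z\to\Z$ satisfies \eqref{Eq:Schreier}, so $L\cong F_n$ by (II).

\section{Background and outline}

\subsection{Profinite genus}
The \emph{genus} of a finitely generated residually finite group $G$ is the set of isomorphism classes of such groups $H$ with $\widehat H\cong\widehat G$. The group $G$ is \emph{profinitely rigid} if its genus has one element. Requiring $H$ to lie in a given class defines the \emph{relative genus}. As in \cite{NB}, a free-by-cyclic group is a group $F_d\rtimes\Z$ with $d$ finite. Our Theorem says that the genus of such a group equals its genus relative to the class of free-by-cyclic groups.

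\subsection{Detecting fibrations}
Friedl \& Vidussi \cite{FV} proved that twisted Alexander polynomials detect fibred $3$-manifolds, and part (II) is a statement of the same kind. Fibring is known to be a profinite invariant among $3$-manifold groups, by Bridson \& Reid \cite{BR} and Jaikin-Zapirain \cite{JZ1}, and among finitely presented subgroup separable groups, by Hughes \& Kielak \cite{HKi}. These results restrict both groups being compared, and free-by-cyclic groups need not be subgroup separable. For an unrestricted group in the genus of a free group, Jaikin-Zapirain \cite{JZ2} proved residual nilpotence.

We borrow several ideas. Replacing a profinite isomorphism on homology by a rational one goes back to Liu \cite{Liu}; multivariable Alexander polynomials are compared profinitely in \cite{CMUY}. The argument of \S\ref{Sec:germs} is Kielak's \cite{Kie} (see also \cite{OS}), which we redo because our group is not known to be finitely generated. Sikorav \cite{Sik} studied invertibility over Novikov rings through finite quotients, and Fisher \cite{Fis} used Novikov rings to find free kernels. Further debts are noted where they occur.

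\subsection{Conventions and quoted results}
We fix a prime $p$ and put $k=\mathbb F_p$. Modules are left modules unless they appear on the left of a tensor product. The augmentation ideal of $kS$ is $I_S$, and the commutator subgroup of $S$ is $S'$. We will use the following.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F:Stallings} A torsion-free group $S$ is free if it is virtually free, or if $I_S$ is projective \cite[Chapter~IV]{DD}.
\item\label{F:AST} Let $\delta$ be a derivation from a group $S$ to a free $kS$-module $P$. Then $P$, with the action $g*y=gy+\delta(g)$, is the vertex set of an $S$-tree. This is a case of the Almost Stability Theorem \cite[III.8.5]{DD}.
\item\label{F:Lewin} Let $K$ be a free group. Submodules of free $kK$-modules are free \cite{Lew1}. The division ring $\cK$ generated by $kK$ in the Malcev--Neumann ring $k((K))$ is the universal field of fractions of $kK$ \cite{Lew2}. So automorphisms of $K$ extend to $\cK$, and a square matrix over $kK$ with invertible augmentation is invertible over $\cK$.
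\item\label{F:FH} If $B=K\rtimes\langle s\rangle$ is finitely generated and $K$ is free of any rank, then there is a finitely generated subgroup $C*F_0\le K$ containing $sCs^{-1}$ such that $B$ is the HNN extension of $C*F_0$ along $C$ with stable letter $s$ \cite[Proposition~2.3]{FH}.
\item\label{F:Roseblade} Finitely generated modules over integral group rings of polycyclic groups are residually finite \cite{Jat,Ros}.
\end{enumerate}

\subsection{Outline}
Sections \ref{Sec:homology}, \ref{Sec:germs} and \ref{Sec:modules} are independent of each other, and \S\ref{Sec:free} uses the last two.
\begin{enumerate}[label=(\Roman*)]
\item In \S\ref{Sec:homology} we show that a profinite isomorphism matches all twisted Alexander polynomials through a single rational change of variables. This carries the fibration of $G$ to a homologically free epimorphism of $H$.
\item In \S\ref{Sec:free} we study the largest residually $p$ quotient $\Lambda$ of the kernel $N$. Using the division ring built in \S\ref{Sec:germs}, we show that $\Lambda$ is finitely generated and has a finite index subgroup $B=K\rtimes\Z$ with $K$ free. By \S\ref{Sec:modules}, the module $H^2(B;kB)$ has a non-zero finite quotient unless it vanishes, and \eqref{Eq:Schreier} forbids such a quotient. So $\Lambda$ is free. Applying this to all finite index subgroups of $H$ gives $N=\Lambda$.
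\end{enumerate}

We do not decide whether the genus is always finite. By the Theorem, the following is equivalent to the first part of \cite[Question~1.2]{NB}.

\begin{question}
Does every free-by-cyclic group have finite genus?
\end{question}

\begin{question}
Is being the mapping torus of an injective endomorphism of a finitely generated free group a profinite property?
\end{question}

\section{The kernel has the homology of a free group}\label{Sec:homology}

\noindent This section proves part (I) of the Theorem.

\begin{proposition}\label{Prop:homology}
Let $G=F_d\rtimes\Z$, and let $H$ be finitely generated with $\widehat H\cong\widehat G$. Then $H$ has a homologically free epimorphism to $\Z$.
\end{proposition}

\subsection{Matched ideals}
Let $A$ and $A^*$ be finitely generated free abelian groups whose profinite completions are identified with one group $\widehat A$. We write $x^v$ for the element $v$ in a group ring. Call ideals $\fa\subseteq\Z[A]$ and $\fa^*\subseteq\Z[A^*]$ \emph{matched} if they have the same image in $(\Z/m)[\widehat A/m\widehat A]$ for all $m$. They then have the same image in every $\Z[\widehat A/m\widehat A]$. Matching respects products. It also respects inclusions, as finitely generated commutative rings are residually finite.

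Let $\MM$ denote logarithmic Mahler measure, which is additive and non-negative on non-zero elements of $\Z[A]$. An irreducible element has measure $0$ exactly when it is, up to a unit, a cyclotomic polynomial $\Phi_l(x^v)$ with $v$ primitive \cite{Boy}. For a finitely generated torsion $\Z[A]$-module $X$ of order $f$, we have
\begin{equation}\label{Eq:Le}
\limsup_{\Gamma}\ \frac{\log|\operatorname{tors}_\Z(X\otimes\Z[A/\Gamma])|}{[A:\Gamma]}=\MM(f),
\end{equation}
where $\Gamma$ ranges over finite index subgroups whose shortest non-zero vector tends to infinity. This is due to Schmidt; see \cite[Theorem~3]{Le}. The order of $\Z[A]/\fa$ is $\gcd\fa$.

\begin{lemma}\label{Lem:Theta}
There is an isomorphism $\Theta\colon A\otimes\Q\to A^*\otimes\Q$ with the following property. Any non-zero matched ideals $\fa,\fa^*$ have greatest common divisors $f,f^*$ such that $\Theta(f)=f^*$ and the ideals $(f),(f^*)$ are matched.
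\end{lemma}

\begin{proof}
Choose representatives $\lambda$ for $\widehat\Z^\times/\{\pm1\}$, one of them $1$, and put $A_\lambda=A\cap\lambda A^*$. We claim that the sum of the $A_\lambda$ is direct. If not, take a shortest relation $v_1+\dots+v_r=0$ with $0\ne v_a\in A_{\lambda_a}$ and distinct $\lambda_a$. Write $v_a=\lambda_aw_a$ with $w_a\in A^*$. Like the $v_a$, the $w_a$ span a group of rank $r-1$, so their integral relations are the multiples of one vector $(n_a)$. By flatness of $\widehat\Z$, we have $(\lambda_a)=\mu(n_a)$ for some $\mu\in\widehat\Z$. Then every $n_a=\pm1$, so $\lambda_1=\pm\lambda_2$, a contradiction. By symmetry the sum of the groups $\lambda^{-1}A_\lambda\le A^*$ is also direct. Hence there is an isomorphism $\Theta$ which equals $\lambda^{-1}$ on each $A_\lambda$.

Let $f=\gcd\fa$ and $f^*=\gcd\fa^*$. The group $\tilde A=A+A^*\le\widehat A$ is free abelian, and $A$ and $A^*$ are direct summands of it because $\widehat A/A$ and $\widehat A/A^*$ are torsion-free. Let $h=\gcd(f,f^*)$ in $\Z[\tilde A]$. This is the order of $\tilde X=\Z[\tilde A]/(\fa,\fa^*)$.

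Put $X=\Z[A]/\fa$. As a module over $\Z[m!A]$, its order is the norm of $f$, which has measure $[A:m!A]\,\MM(f)$. By \eqref{Eq:Le} for this module, there are subgroups $\Gamma_m\le m!A$ along which the ratio in \eqref{Eq:Le} for $X$ tends to $\MM(f)$. Let $\tilde\Gamma_m$ be the kernel of $\tilde A\to A/\Gamma_m$. Its shortest non-zero vector tends to infinity, and matching gives $\tilde X\otimes\Z[\tilde A/\tilde\Gamma_m]=X\otimes\Z[A/\Gamma_m]$. So \eqref{Eq:Le} for $\tilde X$ yields $\MM(h)\ge\MM(f)$, whence $\MM(f/h)=0$. Likewise $\MM(f^*/h)=0$. Thus $f$ and $f^*$ have the same irreducible factors of positive measure, with the same multiplicities. Each of these is supported in a coset of $A$ and in a coset of $A^*$, so up to a unit it lies in $\Z[A_1]$ and is fixed by $\Theta$.

Now suppose that $\Phi_l(x^v)$ divides $f$, with $v$ primitive. Every finite order character of $\widehat A$ sending $v$ to a primitive $l$-th root of unity kills $\fa$, hence $\fa^*$. If $A^*\cap\widehat\Z v=0$, then the support of a non-zero element of $\fa^*$ injects into a finite quotient of $\widehat A/\widehat\Z v$, and one of these characters fails to kill that element. So $\widehat\Z v$ contains a primitive vector of $A^*$, necessarily a unit multiple of $v$. Thus $v\in A_\lambda$ for some $\lambda$.

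If $l$ divides $m$, then $\Phi_l(x^v)$ and $\Phi_l(x^{\Theta v})$ generate the same ideal of $\Z[\widehat A/m\widehat A]$. So they generate matched ideals, as do their powers. Since matching respects inclusions, they have the same multiplicity in $f$ and $f^*$ respectively. The argument is symmetric in $A$ and $A^*$, and multiplying the factors together proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop:homology}}
Identify $\widehat G$ with $\widehat H$. Let $A$ and $A^*$ be the free abelianizations of $G$ and $H$, and take $\Theta$ from Lemma~\ref{Lem:Theta}. Let $\phi_0\colon G\to\Z$ be the given fibration. Choose a rational $r>0$ such that, with $\phi=r\phi_0$, the map $\psi=\phi\Theta^{-1}$ is an epimorphism $H\to\Z$. Let $N=\ker\psi$.

Fix $U\le H$ of index $q$. Then $V=\Z[U\backslash H]$ is a module for both groups. Let $\fa$ be the $q$-th Fitting ideal of the $\Z[A]$-module $(V\otimes\Z[A])\otimes_{\Z G}\ker(\Z G\to\Z)$, and let $\fb$ be the zeroth Fitting ideal of $H_0(G;V\otimes\Z[A])$. Define $\fa^*$ and $\fb^*$ in the same way for $H$. The reductions of these modules to $(\Z/m)[\widehat A/m\widehat A]$ are dual to the groups of $1$-cocycles and of invariants in a finite module. These depend only on the profinite completion. So $\fa,\fa^*$ are matched, as are $\fb,\fb^*$.

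The mapping torus presentation of $G$ gives a chain complex
\[
\Z[A]^{dq}\longrightarrow\Z[A]^{(d+1)q}\longrightarrow\Z[A]^{q},
\]
and $\fa$ and $\fb$ are generated by the maximal minors of its two maps. Consider the minor of the first map which omits the stable letter, and the complementary minor of the second. Under $\phi_0$ they become polynomials of degrees $dq$ and $q$ which are \emph{bimonic}, meaning that both extreme coefficients are units. This holds because the Fox Jacobian of an automorphism is invertible.

In particular the complex is exact over the field of fractions. So complementary maximal minors are all in the same ratio, up to sign. Writing $f=\gcd\fa$ and $g=\gcd\fb$, we conclude that $g\fa=f\fb$, that $\phi(f)$ and $\phi(g)$ are bimonic, and that
\[
\deg\phi(f)-\deg\phi(g)=xq,\qquad\text{where }x=r(d-1).
\]
By Lemma~\ref{Lem:Theta}, we get $g^*\fa^*=f^*\fb^*$, with $\psi(f^*)=\phi(f)$ and $\psi(g^*)=\phi(g)$.

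Now specialize along $\psi\colon\Z[A^*]\to\Z[t^{\pm1}]$. Write $\psi(U)=e\Z$, so that $q=e[N:N\cap U]$. The twisted $H_0$ becomes $\Z[t^{\pm1}]/(t^e-1)$. Hence $\psi(\fb^*)=(t^e-1)$, and $\psi(\fa^*)$ is generated by a bimonic polynomial of degree $e+xq$. The kernel of $\Z[t^{\pm1}]^q\to\Z[t^{\pm1}]/(t^e-1)$ is projective of rank $q$, so
\[
\psi(\fa^*)=\Fitt_0 H_1(H;V\otimes\Z[t^{\pm1}]).
\]
This homology group is therefore finitely generated over $\Z$, and has dimension $e+xq$ after tensoring with any prime field. So it is free abelian of that rank. By Shapiro's lemma it is a sum of $e$ copies of $H_1(N\cap U;\Z)$. This gives \eqref{Eq:Schreier} with $n=x+1$. \qed

\section{Rational germs have Novikov expansions}\label{Sec:germs}

\noindent In this section $\Lambda\ne1$ is a group, not necessarily finitely generated, with finite index normal subgroups $\Lambda=\Lambda_0\ge\Lambda_1\ge\cdots$ of trivial intersection. We assume that $\Lambda_j'\le\Lambda_{j+1}$, and that $E_j=\Lambda_j/\Lambda_j'$ is finitely generated and free abelian.

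Put $Q_j=\Lambda/\Lambda_j'$. Let $\cA_j$ be the Artinian ring obtained from $kQ_j$ by inverting the non-zero elements of $kE_j$. Taking norms shows that denominators can be chosen central. A subgroup $S\le\Lambda$ similarly gives an Artinian subring $\cA_j(S)$, built from its image in $Q_j$. The ring of \emph{germs} $x=(x_j)$ is
\[
\cU=\prod\nolimits_j\cA_j\Big/\bigoplus\nolimits_j\cA_j\ \supseteq\ k\Lambda,
\]
and $\cU(S)$ is the subring defined by the $\cA_j(S)$. Let $\cD(S)\subseteq\cU(S)$ be the smallest subring containing $kS$ and closed under those inverses which exist in $\cU$. Put $\cD=\cD(\Lambda)$.

Given a transversal $\{q\}$ for $\Lambda_i$, every germ is uniquely $\sum x_qq$ with $x_q\in\cU(\Lambda_i)$. We call the $x_q$ its \emph{level $i$ components}. Given an epimorphism $\chi\colon\Lambda_i\to\Z$ and $j\ge i$, let $S_j(\chi)$ be the set of elements of $kE_j$ whose parts of highest and lowest $\chi$-degree are monomials. This set is closed under products and factors.

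\begin{proposition}\label{Prop:germs}
The ring $\cD$ is a division ring, and the following hold.
\begin{enumerate}[label=\normalfont(\roman*)]
\item $\cD$ is an increasing union of subrings $\cD_j\supseteq k\Lambda$ on which $x\mapsto x_j$ is a well-defined homomorphism to $\cA_j$. These are equivariant under automorphisms of $\Lambda$ preserving every $\Lambda_j$.
\item Given a finite set $\Omega\subseteq\cD$, for all large $i$ there is an epimorphism $\chi\colon\Lambda_i\to\Z$ such that $kQ_j\cdot x_j\subseteq S_j(\chi)^{-1}kQ_j$ for all $x\in\Omega$ and all large $j$.
\item Let $\chi\colon\Lambda_i\to\Z$ be an epimorphism with kernel $K$, and let $\chi(s)=1$. The level $i$ components of any $x\in\cD$ have Laurent expansions in $\cD(K)((s))$ and $\cD(K)((s^{-1}))$. If $x_j\in S_j(\chi)^{-1}kQ_j$ for all large $j$, then all the coefficients lie in $kK$.
\end{enumerate}
\end{proposition}

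\subsection{Bounded sets}
Choose translation invariant total orders $\le_j$ on the $E_j$ such that each \emph{refines} the previous one: an element of $E_{j+1}$ with positive image in $E_j$ is positive. Let $O_j$ be the finite set of $\Lambda$-conjugates of $\le_j$. For $o\in O_i$, call an element of $\Lambda_i$ \emph{positive} if its image in $E_i$ is. Any finite set of positive elements is positive under some homomorphism $E_i\to\Z$. A subset of $\Lambda_i$ is \emph{$o$-bounded} if it lies in $F\langle X\rangle_+$, where $F,X\subseteq\Lambda_i$ are finite, $X$ consists of positive elements, and $\langle X\rangle_+$ is the monoid generated by $X$.

\begin{lemma}\label{Lem:bounded}
Let $o\in O_i$.
\begin{enumerate}[label=\normalfont(\roman*)]
\item Label the edges of a finite directed graph by elements of $\Lambda_i$ so that every directed cycle has positive label. Then the labels of paths form an $o$-bounded set, and each is the label of only finitely many paths.
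\item If $\Sigma$ is $o$-bounded, $o'\in O_{i'}$ refines $o$, and $q\in\Lambda_i$, then $\Sigma q^{-1}\cap\Lambda_{i'}$ is $o'$-bounded.
\item Let $l\le i$, and let $\deg g$ be the image of $g$ in $E_l$, with the order refined by $o$. If $\Sigma$ is $o$-bounded and $\deg>c$ on $\Sigma$, then $F$ can be chosen with $\deg>c$ on $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), remove simple cycles from a path one at a time. This writes its label as the label of a simple path times conjugates of labels of simple cycles, with conjugators from a finite set. A homomorphism to $\Z$ which is positive on simple cycles bounds the length of the path. For (ii), apply (i) to the Schreier graph of $\Lambda_{i'}$ in $\Lambda_i$ with respect to $X$, with its edges labelled by Schreier generators. For (iii), take $fx_1\cdots x_m\in\Sigma$. By Dickson's lemma, $f$ and a bounded number of the letters $x_a$ already have total degree greater than $c$. Move those letters to the front, conjugating the others.
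\end{proof}

The formal $k$-linear sums on $\Lambda_i$ with $o$-bounded support form a ring $\cN(o)$. Each $y\in\cN(o)$ has only finitely many terms over each point of $E_i$. So it pushes forward to a formal sum $y_j$ on $Q_j$ for $j\ge i$, and any given term of $y$ is visible in $y_j$ for large $j$. Non-zero elements of $kE_j$ act injectively on such sums, as one sees from lowest terms under a character positive on $X$.

We say that $y$ \emph{represents} $x\in\cU(\Lambda_i)$ if, for all large $j$, we have $dy_j=dx_j$ for some non-zero $d\in kE_j$ with $dx_j\in kQ_j$. The choice of $d$ is immaterial, and each of $x$ and $y$ determines the other. Representation respects sums and products. By Lemma~\ref{Lem:bounded}(ii), it also respects taking components.

For $o\in O_l$ and $i\ge l$, call $x\in\cU(\Lambda_l)$ \emph{tame over $o$ at level $i$} if its level $i$ components are represented in $\cN(o')$ for every $o'\in O_i$ refining $o$. It is then tame at all higher levels. Since $\Lambda_l$ permutes these orders $o'$, the germs which are tame over $o$ at level $i$ form a ring containing $k\Lambda_l$. Let $\cT(o)$ be the union of these rings.

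\begin{lemma}\label{Lem:tame}
Each $\cT(o)$ is a division ring.
\end{lemma}

\begin{proof}
Let $o\in O_l$, and let $x\ne0$ be tame over $o$ at level $i$. Grade by $E_l$, and write $\ini$ for the part of least degree. For each $o'$, the series representing the components of $x$ assemble into a formal sum $y$ on $\Lambda_l$ whose degrees are well ordered. For large $j$, the equation $dy_j=dx_j$ gives $\ini(d)\ini(y)_j=\ini(dx_j)$. So $\ini(y)$ represents a germ $x^0\ne0$ which does not depend on $o'$ and is tame at level $i$. After multiplying $x$ by a group element, we may assume that $x^0$ has degree $0$. Then $x^0\in\cU(\Lambda_l')\subseteq\cU(\Lambda_{l+1})$.

We claim that if $x^0$ is invertible in $\cT(o)$, then so is $x$. The inverse of $x^0$ also has degree $0$. So all series representing $v=1-x(x^0)^{-1}$ have only terms of positive degree. Take a level $i$ at which $v$ is tame, fix $o'\in O_i$ refining $o$, and write $qv=\sum_{q'}v_{qq'}q'$ for $q,q'$ in a transversal of $\Lambda_i$ in $\Lambda_l$. By Lemma~\ref{Lem:bounded}(iii), the series representing $v_{qq'}$ is supported in a set $F_{qq'}\langle X\rangle_+$ with $\deg>\deg q-\deg q'$ on $F_{qq'}$.

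Form a graph on the vertices $q$, with edges from $q$ to $q'$ labelled by $F_{qq'}$ and loops labelled by $X$. All its cycles are positive. By Lemma~\ref{Lem:bounded}(i), the geometric series of the matrix $(v_{qq'})$ converges over $\cN(o')$. Hence $1-v_j$ is not a zero divisor for large $j$, so it is invertible in the Artinian ring $\cA_j(\Lambda_l)$. The geometric series represents the components of the inverse. This proves the claim.

Next, note that an element of $\cU(\Lambda_{l+1})$ is invertible in $\cT(o)$ once it is invertible in $\cT(o')$ for each $o'\in O_{l+1}$ refining $o$.

Suppose first that $x\in k\Lambda_l$, and induct on the size of its support. Monomials are invertible. Otherwise, either $x^0$ has smaller support and we use the claim, or $x=x^0\in k\Lambda_{l+1}$ and we pass to level $l+1$. The latter cannot happen forever, since $\bigcap\Lambda_j=1$. For general $x$, induct on $i-l$. If $i=l$, then $x^0\in k\Lambda_l$. If $i>l$, then $x^0$ is invertible in every $\cT(o')$ with $o'\in O_{l+1}$ refining $o$, by induction. In both cases the claim applies.
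\end{proof}

\subsection{Proof of Proposition~\ref{Prop:germs}}
By Lemma~\ref{Lem:tame}, $\cD$ lies in the division ring $\cT(\le_0)$, so it is a division ring.

(i) The kernel $\mathfrak p$ of $kE_{j+1}\to kE_j$ is a $\Lambda$-invariant prime ideal. Localizing $kQ_{j+1}$ at $\mathfrak p$ gives a subring $\cO_{j+1}\subseteq\cA_{j+1}$ which maps onto $\cA_j$. The kernel $\mathfrak p\cO_{j+1}$ lies in the Jacobson radical. Let $\cU_j$ be the ring of sequences $(x_l)_{l\ge j}$ in which each $x_{l+1}$ lies in $\cO_{l+1}$ and maps to $x_l$. Such a sequence is determined by its germ, and it is invertible in $\cU_j$ if $x_j$ is invertible. So $\bigcup\cU_j$ contains $k\Lambda$ and is closed under inverses. Take $\cD_j=\cD\cap\cU_j$.

(ii) Apply Lemma~\ref{Lem:tame} to the orders $\le_j$ and to their opposites. For large $i$, the level $i$ components of all the elements $qx$, with $x\in\Omega$ and $q$ in a transversal, are represented in both $\cN(\le_i)$ and $\cN(\ge_i)$. Choose $\chi$ positive on the finitely many monoid generators involved for $\le_i$, and negative on those for $\ge_i$. Then all these series have finitely many terms in each $\chi$-degree.

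So, for large $j$, every coordinate over $kE_j$ of an element of $kQ_j\cdot x_j$ is a rational function whose two Laurent expansions along $\chi$ have polynomial coefficients. Fatou's lemma says that if a rational function over a unique factorization domain $R$ has its expansion in $R((s))$, then the lowest coefficient of its reduced denominator is a unit. Hence the reduced denominators lie in $S_j(\chi)$.

(iii) We first show:
\begin{equation}\label{Eq:regular}
\text{if }z\in\cD\text{ and }z_j\in kQ_j\text{ for all large }j,\text{ then }z\in k\Lambda.
\end{equation}
As in (ii), a component of $z$ at a high level is represented by series $y^+$ and $y^-$ for two opposite orders. For large $j$, both push forward to the corresponding component of $z_j$. So $y^+=y^-$, and a set which is bounded for two opposite orders is finite. This proves \eqref{Eq:regular}.

The subring $\sum_q\cD(\Lambda_i)q$ of $\cD$ is finite-dimensional over $\cD(\Lambda_i)$, so it is a division ring and equals $\cD$. The powers of $s$ are independent over $\cU(K)$. So $\cD(\Lambda_i)$ is the Ore field of fractions of the skew Laurent ring $\cD(K)[s^{\pm1}]$, which gives the two expansions.

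Let $w=\sum w_ls^l$ be a component of $x$. Write $cw=b$, where $b,c\in\cD(K)[s^{\pm1}]$ and $c=1+c_1s+\cdots$. For large $j$, the equation $c_jw_j=b_j$ determines the expansion of $w_j$ in $\cA_j(K)((s))$ by the same recursion. So its $l$-th coefficient is $(w_l)_j$ once $j$ is large. If $w_j$ has a denominator in $S_j(\chi)$, this coefficient lies in the image of $kK$. By \eqref{Eq:regular}, $w_l\in k\Lambda\cap\cU(K)=kK$. The same argument applies with $s^{-1}$. \qed

\section{Finitely presented modules have finite quotients}\label{Sec:modules}

\noindent The goal of this section is the following linear analogue of a separability theorem.

\begin{proposition}\label{Prop:modules}
Let $B=K\rtimes\langle s\rangle$ be finitely generated, with $K$ free. Suppose that $H_1(K;k)$ is a torsion-free $k[s^{\pm1}]$-module. Then every non-zero finitely presented $kB$-module $X$ has a non-zero finite quotient.
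\end{proposition}

We write $B$ as an HNN extension of a free group and glue finite quotients along a malnormal pair of subgroups, as Wise \cite{Wis} does for groups. Our starting point is the linear form of Marshall Hall's theorem, which goes back to Lewin \cite{Lew1}.

\begin{lemma}\label{Lem:Hall}
Let $W$ be a finitely generated free group and $Y$ a finitely presented $kW$-module. Every finite subset of $Y$ injects into a finite quotient $Y/Y_0$ with $Y_0$ free.
\end{lemma}

\begin{proof}
Let $Z$ be the span of the translates of a finite generating set by a large ball in $W$. For each free generator $w$, put $Z_w=Z\cap w^{-1}Z$. If the ball is large enough, then $Z$ contains the given subset, and $Y$ is the quotient of $kW\otimes_kZ$ by the elements $w\otimes z-1\otimes wz$ with $z\in Z_w$. Extend each $w\colon Z_w\to Z$ to a linear automorphism $\tilde w$ of $Z$. This makes $Z$ a quotient module of $Y$. The kernel of $kW\otimes Z\to Z$ is free on the elements $w\otimes z-1\otimes\tilde wz$, with $z$ running over a basis of $Z$. Choosing this basis to extend one of $Z_w$ shows that the kernel of $Y\to Z$ is free.
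\end{proof}

\subsection{The splitting}\label{Subsec:splitting}
We first improve \ref{F:FH} so that the edge groups are free factors of $K$; compare \cite{Lin}. Put $F_l=s^lF_0s^{-l}$. The HNN splitting gives $K=K_-*F_0*F_1*\cdots$ with $C\le K_-$. Let $C^*\le K_-$ be the smallest free factor of $K$ containing $C$; it is finitely generated. The free factor $C^**F_0$ contains $sCs^{-1}$, hence $sC^*s^{-1}$. The HNN extension of $C^**F_0$ along $C^*$ maps onto $B$. The kernel of its map to $\Z$ is an increasing union of conjugates of $C^**F_0*F_1*\cdots$, each of which embeds in $B$. So this HNN extension is $B$, and we may assume that $C=C^*$.

The module $H_1(K;k)$ is finitely generated and torsion-free, hence free over $k[s^{\pm1}]$. It contains $H_1(C;k)$ as a finite-dimensional subspace. For large $m$, the translates of this subspace by the powers of $s^m$ are linearly independent. It suffices to find a non-zero finite quotient of $X$ over $\langle K,s^m\rangle$, since we can then coinduce. So we replace $s$ by $s^m$, and $F_0$ by $F_0*\dots*F_{m-1}$.

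Put $W=C*F_0$ and $C_l=s^lCs^{-l}$. Now $B$ is the HNN extension of $W$ identifying the free factors $C_0$ and $C_1$, and
\begin{equation}\label{Eq:independent}
\bigoplus\nolimits_{l\in\Z}H_1(C_l;k)\longrightarrow H_1(K;k)\quad\text{is injective.}
\end{equation}
Being free factors, $C_0$ and $C_1$ are malnormal in $W$. By \eqref{Eq:independent}, their bases together extend to a basis of the pro-$p$ completion of $W$. So every conjugate of $C_0$ meets $C_1$ trivially.

\subsection{The edge module}
The next lemma uses the idea of $L^2$-independence from \cite{AJ}.

\begin{lemma}\label{Lem:edge}
Every finitely generated $kC$-submodule of $X$ is finitely presented.
\end{lemma}

\begin{proof}
Let $\cK$ be as in \ref{F:Lewin}. For $S\le K$ and a $kS$-module $Y$, write $T_S(Y)=\Tor_1^{kS}(\cK,Y)$. This functor is left exact, as $kS$ is hereditary, and it commutes with direct limits. We claim that
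\begin{equation}\label{Eq:Tor}
\bigoplus\nolimits_lT_{C_l}(X)\longrightarrow T_K(X)\quad\text{is injective.}
\end{equation}
By taking direct limits, it suffices to prove this for finitely many $C_l$, with $K$ replaced by a finitely generated subgroup $W_1$ containing them, and with $X$ replaced by a finitely presented $kW_1$-module $Y$. Take $Y_0$ from Lemma~\ref{Lem:Hall}. As $T_S(Y_0)=0$, each $T_S(Y)$ embeds in $T_S(Y/Y_0)$. So we may assume that $Y$ is finite.

Now $T_S(Y)=H_1(S;\cK\otimes_kY)$ is a subspace of $(\cK\otimes_kY)\otimes_{kS}I_S$. On these larger spaces, our map is the Fox Jacobian of the bases of the $C_l$ with respect to a basis of $W_1$, twisted by a homomorphism $g\mapsto\rho(g)g$, where $\rho$ is a finite-dimensional representation. By \eqref{Eq:independent} and \ref{F:Lewin}, the untwisted Jacobian has a right inverse over $k((W_1))$. The twisting extends termwise to a ring homomorphism from $k((W_1))$ to matrices over $k((W_1))$. So the twisted Jacobian also has a right inverse, and \eqref{Eq:Tor} follows.

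The space $T_K(X)=\Tor_1^{kB}(\cK[s^{\pm1}],X)$ is a finitely generated module over the Noetherian domain $\cK[s^{\pm1}]$, because $X$ is finitely presented. The left side of \eqref{Eq:Tor} is a free submodule of rank $\dim T_C(X)$. Hence $T_C(X)$ is finite-dimensional, and so is $T_C(Y)$ for every $kC$-submodule $Y\le X$. If $Y=(kC)^a/R$, then $R$ is free by \ref{F:Lewin}, of rank at most $a+\dim T_C(Y)$.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop:modules}}
After adding generators, we may present $X$ by a finite tuple $e$ and finitely many relations, each a $kW$-linear combination of $e$ and $se$. Let $Y$ be the $kW$-module on two tuples $e_0,e_1$ with the corresponding relations, together with all $kC_0$-linear relations which $e$ satisfies in $X$, imposed on $e_0$, and their conjugates by $s$, imposed on $e_1$. By Lemma~\ref{Lem:edge}, $Y$ is finitely presented.

The map $Y\to X$ is injective on $Z_0=kC_0e_0$ and on $Z_1=kC_1e_1$. So multiplication by $s$ gives a semilinear isomorphism $\theta\colon Z_0\to Z_1$, and $Z_0\ne0$. A $kW$-linear map $f$ from $Y$ to a $kB$-module induces a $kB$-linear map from $X$, provided that $sf(z)=f(\theta z)$ for $z\in Z_0$.

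Choose a free submodule $Y_0\le Y$ of finite index. Fixing a basis of $Y_0$ gives each of its elements a finite support in the Cayley tree of $W$. For $a=0,1$, the $kC_a$-module $Z_a\cap Y_0$ is finitely generated. So its elements are supported in a $C_a$-cocompact subtree $\mathbb T_a$ containing $1$. Each coset $\gamma=gC_a$ has a tree $\mathbb T_\gamma=g\mathbb T_a$. By malnormality, the trees of distinct cosets meet in diameter at most some $\delta$.

The submodule $\{z\in Z_0\cap Y_0:\theta z\in Y_0\}$ has finite index in $Z_0$. It is free over $kC_0$, hence residually finite. It has finitely many $C_0$-orbits of elements $z$ for which $z$ or $\theta z$ has support of diameter at most $4\delta+4$. So it contains a submodule $D_0$, proper and of finite index in $Z_0$, such that every non-zero element of $D_0$ or of $D_1=\theta D_0$ has support of diameter greater than $4\delta+4$. We claim that
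\begin{equation}\label{Eq:cancellation}
(kW\cdot D_0+kW\cdot D_1)\cap Z_a=D_a\qquad(a=0,1).
\end{equation}
An element of the left side gives a relation $\sum_\gamma y_\gamma=0$ in $Y_0$. Here $y_\gamma\in Z_a\cap Y_0$ for $\gamma=C_a$, and $y_\gamma\in gD_b$ for every other coset $\gamma=gC_b$. We must show that these other terms vanish.

Suppose not, and let $v$ be a point farthest from $1$ in the union of the supports. Then $v$ has distance greater than $2\delta+2$ from $1$, and it lies in the supports of two different terms. For each such term, $\mathbb T_\gamma$ contains the initial segment of $[v,1]$ of length $\delta+1$. This is clear for $\gamma=C_a$. For any other $\gamma$, the support contains a point at distance greater than $2\delta+2$ from $v$ and no farther from $1$, and at least half of the geodesic from $v$ to that point runs along $[v,1]$. This contradicts the choice of $\delta$, and proves \eqref{Eq:cancellation}.

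The module $Y/(kW\cdot D_0+kW\cdot D_1)$ is finitely presented. By \eqref{Eq:cancellation} and Lemma~\ref{Lem:Hall}, it has a finite quotient $V$ into which both $Z_0/D_0$ and $Z_1/D_1$ inject. Let $\overline W$ be the quotient of $W$ by a characteristic finite index subgroup acting trivially on $V$. The isomorphism $C_0\to C_1$ of free factors extends to an automorphism of $W$, so it induces an isomorphism $\overline C_0\to\overline C_1$ of their images in $\overline W$.

Group algebras of finite groups are self-injective. So $V$ embeds in a finite free $k\overline W$-module $V^+$, which is free of the same rank over $k\overline C_0$ and $k\overline C_1$. An isomorphism between submodules of two isomorphic finite injective modules extends to the whole modules, by uniqueness of injective hulls and the Krull--Schmidt theorem. Hence $\theta\colon Z_0/D_0\to Z_1/D_1$ extends to a semilinear automorphism of $V^+$. Letting $s$ act by it makes $V^+$ a finite $kB$-module which receives a non-zero map from $X$. \qed

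\section{The kernel is free}\label{Sec:free}

\noindent We now prove part (II). Let $H$ be finitely generated, and let $\psi\colon H\to\Z$ be homologically free of rank $n$, with kernel $N$. Choose $t$ with $\psi(t)=1$. Define
\[
N_0=N,\qquad N_{j+1}=N_j'N_j^p,\qquad R=\bigcap\nolimits_jN_j,\qquad\Lambda=N/R.
\]
A finite index subgroup of $N$ which is normalized by a power of $t$ has the form $N\cap U$, so \eqref{Eq:Schreier} applies to it. Inductively, each $N_j$ has finite index in $N$, and $E_j=N_j/N_j'$ is free abelian of finite rank. Thus $R$ is the smallest normal subgroup with residually $p$ quotient, and $R\le N_j'$ for all $j$. The main step is the following.

\begin{proposition}\label{Prop:Lambda}
The group $\Lambda$ is free of rank $n$.
\end{proposition}

This is clear for $n=0$, so assume that $n\ge1$. The subgroups $\Lambda_j=N_j/R$ satisfy the hypotheses of \S\ref{Sec:germs}, whose notation we keep. Conjugation by $t$ acts on all the objects defined there.

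Put $M=k\Lambda\otimes_{kN}I_N$ and $M_j=kQ_j\otimes_{k\Lambda}M$, and let $n_j=n[N:N_j]$. Choose $x_1,\dots,x_n\in N$ giving a basis of $H_1(N;k)$. Let $P\le M$ be the submodule generated by the $x_a-1$. As $H$ is finitely generated, there is a finitely generated submodule $L\ge P$ with $M=\sum_{l\in\Z}t^lL$. Write $L[a,b]=\sum_{a\le l\le b}t^lL$, and use a subscript $j$ for images in $M_j$.

\subsection{The virtually abelian quotients}

\begin{lemma}\label{Lem:fibres}
The $kE_j$-module $M_j$ is torsion-free. For every ideal $\fa\le kE_j$ of finite index, $M_j/\fa M_j$ is free of rank $n_j$ over $kE_j/\fa$. Moreover, $P_j$ is free over $kQ_j$ on the $x_a-1$.
\end{lemma}

\begin{proof}
Let $J=\ker(\Z N\to\Z)$. For a subgroup $S\le N$ there is an exact sequence
\[
0\to H_1(S;\Z)\to\Z\otimes_SJ\to\Z[S\backslash N]\to\Z\to0.
\]
So if $S=N\cap U$, then $\Z\otimes_SJ$ is free abelian of rank $n[N:S]$. Let $S$ be the preimage of $mE_j$, and put $\overline E=E_j/mE_j$ and $Y=\Z\otimes_SJ$. The coinvariants of $Y$ under any subgroup of $\overline E$ of index $e$ are then free abelian of rank $n_je$.

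By Artin's induction theorem, $\Q\otimes Y$ is free of rank $n_j$ over $\Q\overline E$. By counting dimensions, $k\otimes Y$ is free over the Sylow $p$-subgroup of $\overline E$, hence projective. It has the Brauer character of a free module, so it is free of rank $n_j$. Every ideal of finite index contains the kernel of $kE_j\to k\overline E$ for some $m$. This proves the second assertion.

Hence the completion of $M_j$ at each maximal ideal is free of rank $n_j$. As $M_j$ is finitely generated over the polycyclic group $H/N_j'$, it embeds in the product of these completions by \ref{F:Roseblade}. So it is torsion-free. Finally, $N/N_j$ is a finite $p$-group. By Nakayama's lemma, the $n_j$ translates of the $x_a-1$ by a transversal of $N_j$ span the fibre of $M_j$ at the augmentation ideal. They are therefore a basis of the completion there, and so are independent.
\end{proof}

The use of Frobenius in the next proof follows Borisov \& Sapir \cite{BS}.

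\begin{lemma}\label{Lem:rank}
The elements $x_a-1$ form a basis of $\cD\otimes_{k\Lambda}M$.
\end{lemma}

\begin{proof}
A linear dependence would specialize to $\cA_j\otimes M$ for large $j$, by Proposition~\ref{Prop:germs}(i), contradicting Lemma~\ref{Lem:fibres}. So it suffices to bound the dimension by $n$.

The space $\cD\otimes M$ is finitely generated over the principal ideal domain $\cD[t^{\pm1}]$. If its dimension exceeds $n$, then it has a quotient module of finite dimension $r>n$. Choose a basis of this quotient from the image of $M$. Let $\Omega\subseteq\cD$ be the finite set of coordinates of generators of $L$ and of the images of the basis under $t^{\pm1}$. Let $\cO$ be the ring generated by $k\Lambda$ and all $t$-conjugates of $\Omega$. Then we have a map $M\to\cO^r$ whose image contains the standard basis.

Choose $j$ with $\Omega\subseteq\cD_j$, and a common central denominator $c\in kE_j$ for the image of $\Omega$ in $\cA_j$. Let $q$ be a large power of $p$. The group $E_j/(t-q)E_j$ is finite of order prime to $p$, and the support of $c$ injects into it. So it has a character $\zeta$, with values in $\overline k$, such that $\zeta(c)\ne0$. Since $\zeta\circ t=\zeta^q$, the character $\zeta$ is non-zero on every $t$-conjugate of $c$.

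Hence $V=\overline k_\zeta\otimes_{kE_j}kQ_j$ is a right $\cO$-module, and $V\otimes M$ maps onto $V^r$. But $\dim V\otimes M=n_j=n\dim V$ by Lemma~\ref{Lem:fibres}, a contradiction.
\end{proof}

\begin{lemma}\label{Lem:projective}
For all large $j$, the module $M_j$ is finitely generated and projective of rank $n_j$ over $kE_j$, and it equals $kQ_j\otimes_{k\Lambda}I_\Lambda$.
\end{lemma}

\begin{proof}
By Lemma~\ref{Lem:rank}, the finitely many generators of $L$ and the elements $t^{\pm1}(x_a-1)$ lie in the span of $P$ in $\cA_j\otimes M$ for large $j$. This span is then $t$-invariant, so it is everything. Thus $M_j$ is torsion-free of rank $n_j$.

Given a maximal ideal $\fm$, choose elements of $M_j$ forming a basis of its completion at $\fm$. The coordinates of any element of $M_j$ in this basis lie both in the field of fractions and in the completed local ring, hence in the local ring. So $(M_j)_\fm$ is free of rank $n_j$.

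Let $M^+=\sum_{l\ge0}t^lL_j$. Suppose that $t^{-1}M^+\ne M^+$, and choose $\fm$ at which they differ. Some power $t^e$, with $e>0$, fixes $\fm$, since $\fm$ has finite index. Then the modules $(t^{-le}M^+)_\fm$ form a strictly increasing chain in the Noetherian module $(M_j)_\fm$, which is absurd. So $t^{-1}L_j\subseteq L_j[0,m]$ for some $m$. Symmetrically, $tL_j\subseteq L_j[-m,0]$ for some $m$. Hence $M_j$ is finitely generated, and projective.

The kernel of $M\to I_\Lambda$ is generated by the elements $g-1$ with $g\in R$. Such an element vanishes in $k\otimes_SI_N$ whenever $S$ is normal of $p$-power index in $N$ and $H_1(S;k)$ is finite. So it vanishes in the completion of $M_j$ at the augmentation ideal, and therefore in $M_j$.
\end{proof}

It follows that the coordinates given by Lemma~\ref{Lem:rank} factor through a $k\Lambda$-linear map
\[
\kappa\colon I_\Lambda\longrightarrow\cD^n,
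\]
which identifies $P$ with $(k\Lambda)^n$. For large $j$, the entry $\kappa(u)_j$ gives the coordinates of $u$ in $\cA_j\otimes M$.

\subsection{One character for the whole module}
Proposition~\ref{Prop:germs}(ii) handles only finitely many elements, and we do not yet know that $M$ is finitely generated. The next lemma removes this difficulty. Call a $kE_j$-module \emph{small} if its localizations at all primes of height one vanish.

\begin{lemma}\label{Lem:character}
For all large $i$ there is an epimorphism $\chi\colon\Lambda_i\to\Z$ such that $M_j\subseteq S_j(\chi)^{-1}P_j$ for all large $j$.
\end{lemma}

\begin{proof}
We first find $m$ such that $M_j/L_j[0,m]$ is small for all large $j$. By Proposition~\ref{Prop:germs}(ii), there are $i$, large enough for Lemma~\ref{Lem:projective}, and $\eta\colon\Lambda_i\to\Z$ such that $L_j[-1,1]\subseteq S_j(\eta)^{-1}P_j$ for large $j$. Choose $m$ with $L_i[0,m]=M_i=L_i[-m,0]$.

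Fix a large $j$, and put $Y=L_j[-1,m]/L_j[0,m]$. This is a quotient of $L_j[-1,0]/P_j$, so it is killed by some $b\in S_j(\eta)$. Hence $Y$ is finitely generated over $kE^0$, where $E^0$ is the kernel of $\eta$ on $E_j$.

Let $K=\ker\eta$. Then $k\otimes_{E^0}M_j=k\otimes_{K\cap\Lambda_j}M$ is a module for the finite $p$-group $K/(K\cap\Lambda_j)$, and its coinvariants are a quotient of $M_i$. By Nakayama's lemma, $L[0,m]$ maps onto it. So $L_j[0,m]$ equals $M_j$ locally at every maximal ideal containing $I_{E^0}$, and therefore $Y=I_{E^0}Y$. It follows that $Y$ is killed by an element of $1+I_{E^0}\subseteq kE^0$. This element is coprime to $b$, so $Y$ is small.

In the same way, $L_j[-m,1]/L_j[-m,0]$ is small. Now translate by powers of $t$. Extending any window of length at least $m$ by one step, in either direction, gives a small quotient. So $M_j/L_j[0,m]$ is small.

Apply Proposition~\ref{Prop:germs}(ii) again to find $\chi$ with $L_j[0,m]\subseteq S_j(\chi)^{-1}P_j$ for large $j$. A free module over a unique factorization domain is the intersection of its localizations at primes of height one. So the same inclusion holds for $M_j$.
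\end{proof}

Fix such $i$ and $\chi$, with $i$ large enough for Lemma~\ref{Lem:projective}. Put $B=\Lambda_i$ and $K=\ker\chi$, and choose $s$ with $\chi(s)=1$.

\begin{lemma}\label{Lem:K}
The group $K$ is free, and $\Lambda$ is finitely generated. Moreover, $H_1(K;k)$ is a free $k[s^{\pm1}]$-module of rank $(n-1)[\Lambda:B]$.
\end{lemma}

\begin{proof}
The module $\overline M=k\otimes_KI_\Lambda=k[s^{\pm1}]\otimes_{kE_i}M_i$ is free of rank $n_i$ over $k[s^{\pm1}]$. The last assertion follows from the exact sequence $0\to H_1(K;k)\to\overline M\to k[K\backslash\Lambda]\to k\to0$.

By Lemma~\ref{Lem:character} and Proposition~\ref{Prop:germs}(iii), expanding the components of $\kappa$ gives $kB$-linear maps
\[
\pi_\pm\colon I_\Lambda\longrightarrow kK((s^{\pm1}))^{n_i}.
\]
Both restrict to the standard inclusion on $P\cong(kB)^{n_i}$. As in Ranicki \cite{Ran}, we truncate them by degree in $s$:
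\[
\varpi_m(u)=(\pi_+u)_{<m}+(\pi_-u)_{\ge m}.
\]
This is a finite sum, so $\varpi_m=s^m\varpi_0s^{-m}$ is a $kK$-linear retraction $I_\Lambda\to P$. Let $T=\ker\varpi_0$. Then $\overline T=k\otimes_KT$ is a complement in $\overline M$ to a submodule of full rank, so it is finite-dimensional. As $\overline M$ is free, $\overline T\cap s^m\overline T=0$ for some $m$.

Now $I_\Lambda$ is the direct sum of $I_K$ and a free $kK$-module. So
\[
f=(\varpi_0,\varpi_m)\colon I_K\longrightarrow P\oplus P
\]
is a map to a free $kK$-module which is injective after applying $k\otimes_K-$. Let $\delta(g)=f(g-1)$. We claim that the action of $K$ in \ref{F:AST} is free.

Suppose that $\delta(g)=(g-1)y$, and let $\overline K$ be any finite $p$-quotient of $K$. The ring $k\overline K$ is local with nilpotent radical. A map to a free module over such a ring which is injective modulo the radical is split injective. Hence $g-1=(g-1)y'$ for some $y'$ in $k\overline K\otimes I_K$. Mapping to $I_{\overline K}$ gives $(g-1)(1-z)=0$ with $z$ nilpotent, so $g$ is trivial in $\overline K$. As $K$ is residually $p$, we get $g=1$. Thus $K$ acts freely on a tree, and is free.

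Consequently $I_\Lambda$ is a free $kK$-module, and so is $T$ by \ref{F:Lewin}. The rank of $T$ is $\dim\overline T<\infty$. So $I_\Lambda=P\oplus T$ is finitely generated over $k\Lambda$, and $\Lambda$ is finitely generated.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop:Lambda}}
By Lemma~\ref{Lem:K} and \ref{F:FH}, the group $B$ has a finite aspherical $2$-complex. Computing with coefficients $k[s^{\pm1}]$ shows that its Euler characteristic is $(1-n)[\Lambda:B]$.

Let $B_0\le B$ have finite index. As $\Lambda$ is finitely generated, $B_0$ is normalized by a power of $t$. So \eqref{Eq:Schreier} applies to its preimage in $N$, and gives $\dim H_1(B_0;k)\le1+(n-1)[\Lambda:B_0]$. Comparing with the Euler characteristic, we find that $H^2(B_0;k)=0$.

The module $X=H^2(B;kB)$ is finitely presented, and for normal $B_0$ its $B_0$-coinvariants are $H^2(B_0;k)$. So $X$ has no non-zero finite quotient. By Proposition~\ref{Prop:modules}, $X=0$. The second boundary map of the $2$-complex therefore splits over $kB$, and $I_B$ is projective. Every non-trivial element of $\Lambda$ has non-trivial image in some $E_j$, so $\Lambda$ is torsion-free. By \ref{F:Stallings}, $B$ and then $\Lambda$ are free. The rank of $\Lambda$ is $\dim H_1(N;k)=n$. \qed

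\subsection{Proof of the Theorem}
Part (I) is Proposition~\ref{Prop:homology}. For part (II), let $U$ be a finite index normal subgroup of $H$, and put $N_U=N\cap U$. After rescaling, $\psi|_U$ is homologically free of rank $1+(n-1)[N:N_U]$. By Proposition~\ref{Prop:Lambda}, the largest residually $p$ quotient $N_U/R_U$ of $N_U$ is free of this rank. Here $R_U$ is normal in $H$, and $R_U\le R\cap N_U'$.

We claim that $N/R_U$ is torsion-free. Let $g\in N$ have finite order modulo $R_U$, and put $S=\langle g\rangle N_U=N\cap\langle g\rangle U$. Since $R_U\le S'$ and $H_1(S;\Z)$ is torsion-free, we have $g\in S'\le N_U$. As $N_U/R_U$ is free, $g\in R_U$.

By \ref{F:Stallings}, $N/R_U$ is free, and Schreier's formula shows that it has rank $n$. It maps onto $\Lambda\cong F_n$. Finitely generated free groups are Hopfian, so $R=R_U\le U$. This holds for every $U$, and $H$ is residually finite. Hence $R=1$, and $N=\Lambda\cong F_n$. \qed

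\end{document}
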